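\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\HH}{\boldsymbol{H}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\find}{{\rm ind}_f}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Sq}{{\rm Sq}}
\newcommand{\Sd}{{\rm Sd}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\hS}{\widehat{S}}

\title{$\ZZ_2$-indices of products and the topological Hedetniemi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
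\subjclass[2020]{Primary 55P91, 05C15, Secondary 55P60, 55Q51}

\begin{document}

\begin{abstract}
The $\ZZ_2$-index $\ind(X)$ is the least dimension of an antipodal sphere to which $X$ maps equivariantly. The topological Hedetniemi conjecture states that $\ind(X\times Y)=\min\{\ind(X),\ind(Y)\}$ for finite free $\ZZ_2$-complexes. We disprove it, and we determine all triples $(\ind(X),\ind(Y),\ind(X\times Y))$. In particular, two complexes of arbitrarily large index can have a product of index $3$, and this value is the least possible.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a free $\ZZ_2$-complex. Its {\it $\ZZ_2$-index} $\ind(X)$ is the least $n$ for which $X$ has a $\ZZ_2$-map to the sphere $S^n$ with the antipodal action. If $X\times Y$ is given the diagonal action, the projections show that $\ind(X\times Y)\le\min\{\ind(X),\ind(Y)\}$. The purpose of this paper is to find out exactly how small the left side can be.

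The question comes from graph coloring. Hedetniemi's conjecture asserted that $\chi(G\times H)=\min\{\chi(G),\chi(H)\}$ for finite graphs $G$ and $H$. Let $\HH(n)$ be the statement that $\chi(G\times H)=n$ forces $\min\{\chi(G),\chi(H)\}=n$, and let $\HH'(n)$ be the corresponding statement for indices of finite $\ZZ_2$-complexes. Matsushita \cite{Matsushita} and Wrochna \cite{Wrochna} independently proved that $\HH(n)$ implies $\HH'(n-2)$. Matsushita asked whether $\HH'(n)$ ever fails, and Wrochna conjectured that it does not.

\begin{conj}[Topological Hedetniemi conjecture] \label{conj}
All finite free $\ZZ_2$-complexes $X$ and $Y$ satisfy $\ind(X\times Y)=\min\{\ind(X),\ind(Y)\}$.
\end{conj}

Hedetniemi's conjecture has since been disproved by Shitov \cite{Shitov}. It is now known that $\HH(n)$ holds for $n\le3$ (El-Zahar and Sauer \cite{ES}) and fails already for $n=4$ (Tardif \cite{Tardif}). Raanes \cite{Raanes} showed that $\chi(G\times H)$ can even stay bounded while $\chi(G)$ and $\chi(H)$ tend to infinity. (The bound stated there is $4$; according to \cite{Zeiss}, a corrected form of the argument gives $5$.)

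None of this decides Conjecture \ref{conj}. The statements $\HH'(0)$ and $\HH'(1)$ are true \cite{Matsushita, Wrochna}. Daneshpajouh, Karasev, and Volovikov \cite{DKV} proved the conjecture when one factor is a sphere, and proved its analogue for the homological index. For finite groups which are neither cyclic of prime power order nor generalized quaternion, the analogous conjecture was disproved by Bui and Daneshpajouh \cite{BD}, and Daneshpajouh \cite{D} made the gap arbitrarily large. In \cite{D}, Conjecture \ref{conj} is listed as open, and so is the weaker question of whether
$$T_{\ZZ_2}(n)=\min\{\ind(X\times Y)\;|\;\ind(X)=\ind(Y)=n\}$$
tends to infinity. Our main result settles both.

\begin{thm} \label{main}
Let $a$, $b$, and $c$ be non-negative integers. There are finite free $\ZZ_2$-complexes $X$ and $Y$ with
$$\ind(X)=a,\qquad \ind(Y)=b,\qquad \ind(X\times Y)=c$$
if and only if one of the following holds:
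\begin{enumerate}
\item $c=\min\{a,b\}$;
\item $3\le c<\min\{a,b\}$;
\item $c=2$ and $\min\{a,b\}=3$.
\end{enumerate}
\end{thm}

Thus $\HH'(n)$ is false for every $n\ge2$. Hence $\HH(n)$ and $\HH'(n-2)$ hold for exactly the same $n$, and the implication of Matsushita and Wrochna is an equivalence. The theorem also gives
$$T_{\ZZ_2}(n)=n\ \ (n\le2),\qquad T_{\ZZ_2}(3)=2,\qquad T_{\ZZ_2}(n)=3\ \ (n\ge4).$$

We mention two consequences. The first answers Csorba's question of whether the inequality $\ind(X*Y)\le\ind(X)+\ind(Y)+1$ for joins can be arbitrarily far from an equality (see \cite{D}).

\begin{cor} \label{cor join}
For every $n$ there are finite free $\ZZ_2$-complexes $X$ and $Y$ of index $n$ with $\ind(X*Y)\le n+4$.
\end{cor}

The second concerns the box complex $B(G)$ of a graph. Recall that a graph $J$ is {\it multiplicative} if a homomorphism $G\times H\to J$ exists only when $G$ or $H$ has a homomorphism to $J$.

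\begin{cor} \label{cor graph}
Let $J$ be a finite simple graph admitting a $\ZZ_2$-map $S^3\to|B(J)|$. For every $n$ there are finite simple graphs $G$ and $H$ whose box complexes have index at least $n$, and such that $G\times H$ has a homomorphism to $J$. In particular, $J$ is not multiplicative.
\end{cor}

By Lov\'asz \cite{Lovasz}, this applies to every Kneser graph of chromatic number at least $5$.

Here is the idea of the construction. The examples of \cite{Raanes}, \cite{BD}, and \cite{D} play two different subgroups of prime order against each other, which cannot be done within $\ZZ_2$. We use two different reasons for a large index instead. The complex $Y$ is obtained from Bousfield's $v_1$-periodization of a sphere, and its index is large because of McGibbon's extension of the Sullivan conjecture. The complex $X$ lies in a space of maps from $Y$ to the sphere, in analogy with the exponential graphs of \cite{ES}. This space has no $v_1$-periodic homotopy, and $K$-theory then shows that its index is infinite. The argument uses compactness and does not bound the size of $X$ and $Y$.

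The paper is organized as follows. Section 2 collects the results from homotopy theory that we use. Section 3 produces counterexamples from what we call admissible complexes, and Section 4 gives two kinds of such complexes. In Section 5 we show that a product can map to $S^2$ only if some factor maps to $S^3$. Theorem \ref{main} and its corollaries are proved in Section 6.

\section{Preliminaries}

\subsection{$\ZZ_2$-spaces}
All spaces are compactly generated, and every involution is denoted by $\tau$. We write $\overline X$ for the orbit space of a free $\ZZ_2$-space $X$, and $E_h=(E\times S^\infty)/\ZZ_2$ for the Borel construction of a $\ZZ_2$-space $E$. Let $\find(E)$ be the supremum of the indices of the finite free $\ZZ_2$-complexes which have a $\ZZ_2$-map to $E$.

If a $\ZZ_2$-map is a weak equivalence of the underlying spaces, then it induces a bijection on $\ZZ_2$-homotopy classes of maps from any free $\ZZ_2$-complex. We may therefore replace a $\ZZ_2$-space by the realization of a free $\ZZ_2$-simplicial set whenever it is convenient.

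Let $\sigma\in K^0(E_h)$ be the class of the complex line bundle given by the sign representation. On $\RP^{2s-1}$ the sum of $s$ copies of this bundle has a nowhere zero section. Hence
\begin{equation} \label{eq K}
(1-\sigma)^s=2^{s-1}(1-\sigma)=0\quad\text{in }K^0(\overline X)\qquad\text{if }\ind(X)\le2s-1.
\end{equation}

\subsection{Completions}
We denote the Bousfield--Kan $2$-completion \cite{BK} by a hat. For $n\ge2$, let $\hS^n$ be the completion of a finite $\ZZ_2$-simplicial set realizing the antipodal $S^n$. It is a $\ZZ_2$-space, and $S^n\to\hS^n$ is a mod $2$ homology equivalence. The functor $\Map(-,\hS^n)$ takes mod $2$ homology equivalences to weak equivalences.

We call a connected space $F$ {\it negligible} if the based mapping space $\Map_*(F,\hS^n)$ is weakly contractible for all $n\ge2$. The following theorem rests on Miller's proof of the Sullivan conjecture \cite{Miller}.

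\begin{thm}[McGibbon \cite{McGibbon}] \label{thm McG}
A connected infinite loop space whose fundamental group is a torsion group is negligible.
\end{thm}

McGibbon proves this with the profinite completion of any finite nilpotent complex as the target, and $\hS^n$ is a factor of the profinite completion of $S^n$. We write $F\langle j\rangle$ for the $j$-connected cover of $F$. Part (1) of the next lemma is Zabrodsky's lemma (see \cite{Miller}).

\begin{lem} \label{lem Zab}
\begin{enumerate}
\item If all homotopy fibers of $E\to B$ are negligible, then $\Map(B,\hS^n)\to\Map(E,\hS^n)$ is a weak equivalence.
\item If $F$ is connected and $\Omega F$ is negligible, then $F$ is negligible.
\item Let $F$ be a connected space whose homotopy groups are abelian torsion groups. If $F\langle j\rangle$ is negligible for some $j$, then so is $F$.
\end{enumerate}
\end{lem}
\begin{proof}
The space $\Map(E,\hS^n)$ is the space of sections of a fibration over $B$ with fibers $\Map(E_b,\hS^n)\simeq\hS^n$, where $E_b$ is the homotopy fiber over $b$. This gives (1). For (2), apply (1) to the path fibration. For (3), apply (1) and Theorem \ref{thm McG} to the fibrations $F\langle i\rangle\to F\langle i-1\rangle\to K(\pi_iF,i)$ for $i=j,\dots,1$.
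\end{proof}

The next lemma uses Sullivan's compactness argument \cite{Sullivan}.

\begin{lem} \label{lem descent}
Let $Y_0$ be a free $\ZZ_2$-complex, and let $E\to Y_0$ be a $\ZZ_2$-map with negligible homotopy fibers. If $n\ge2$ and $\find(E)\le n$, then there is a $\ZZ_2$-map $Y_0\to\hS^n$.
\end{lem}
\begin{proof}
We regard $E$ and $\hS^n$ as simplicial sets, with $E$ free. The completion of a finite simplicial set is the totalization of a cosimplicial simplicial set which is finite in each bidegree. So $\hS^n$ is a Kan complex and a simplicial profinite set. For each finite invariant $E'\subset E$, the equivariant simplicial maps $E'\to\hS^n$ thus form a compact Hausdorff space, which is non-empty since $\ind(E')\le n$. The inverse limit of these spaces is non-empty, so there is a $\ZZ_2$-map $E\to\hS^n$.

By Lemma \ref{lem Zab}, $\Map(Y_0,\hS^n)\to\Map(E,\hS^n)$ is an equivariant weak equivalence, and so it induces a weak equivalence of homotopy fixed points. Since $Y_0$ and $E$ are free, these are the spaces of $\ZZ_2$-maps.
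\end{proof}

\subsection{$v_1$-periodic homotopy}
Fix $k\ge5$ so large that the Moore space $M=S^k\cup_2e^{k+1}$ has an Adams map $\Sigma^8M\to M$ which is a suspension \cite{Adams}. This map induces an isomorphism in $K$-theory. The {\it $v_1$-periodic homotopy groups} of a based space $F$ are the colimits of the groups $[\Sigma^{i+8j}M,F]$ along it, as $j\to\infty$. They do not change on passing to connected covers, and a fibration gives a long exact sequence of them.

Let $V$ be the cofiber of the Adams map, and let $F\to PF$ be the functorial nullification with respect to $V$ \cite{Bousfield1, Farjoun}. The space $\Map_*(V,PF)$ is weakly contractible, and up to homotopy $PF$ is built from $F$ by coning off maps from $V$ and its suspensions. Hence, for simply connected $F$, the homotopy fiber of $F\to PF$ is $(k-1)$-connected and has $2$-primary torsion homotopy groups. We need two theorems due essentially to Bousfield.

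\begin{thm} \label{thm Bous}
Let $F$ be simply connected.
\begin{enumerate}
\item The map $F\to PF$ induces an isomorphism on $v_1$-periodic homotopy groups.
\item If the homotopy groups of $F$ are $2$-primary torsion and its $v_1$-periodic homotopy groups vanish, then $\widetilde K_*(F)=0$.
\end{enumerate}
\end{thm}

For (1), see \cite{Bousfield1}, Section 4.6 of \cite{Bousfield2}, or Section 3 of \cite{BHM}. Part (2) is Proposition 3.4 of \cite{BHM}, applied with $n=1$ to the map from $F$ to a point.

\section{Periodizations of spheres and mapping spaces}

In this section we reduce the construction of counterexamples to an extension problem in low dimensions. Let $d\in\{2,3\}$. Put $T=PS^d$, and let $T_0$ be its functorial third Postnikov section, which is also the third Postnikov section of $S^d$. Both are $\ZZ_2$-spaces. Using mapping path spaces, we arrange $\ZZ_2$-maps
$$S^d\longrightarrow\widetilde S\longrightarrow T\longrightarrow T_0,$$
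of which the first is a $\ZZ_2$-homotopy equivalence and the other two are fibrations. Let $\Phi$ be the fiber of $\widetilde S\to T$, and let $\Psi\simeq T\langle3\rangle$ be the fiber of $T\to T_0$. The homotopy groups of $\Phi$ are $2$-primary torsion, and its $v_1$-periodic homotopy groups vanish by Theorem \ref{thm Bous}. The homotopy groups of $\Psi$ are torsion, because $\pi_i(S^d)$ is finite for $i\ge4$.

We start with two lemmas, one for each factor.

\begin{lem} \label{lem negligible}
The space $\Omega^2\Psi$ is negligible.
\end{lem}
\begin{proof}
Put $A=\Map_*(\Sigma M,T)$. Since $\Map_*(V,T)$ is weakly contractible, the Adams map induces a weak equivalence $A\to\Omega^8A$. Hence $A$ is an infinite loop space.

Put $H=\Omega^{k+1}(T\langle k+2\rangle)$. This is a simply connected space with torsion homotopy groups. The degree $2$ map of $S^{k+1}$ induces a map $2:H\to H$ with homotopy fiber $\Map_*(\Sigma M,T\langle k+2\rangle)$. This fiber is a connected loop space with torsion homotopy groups, and its highly connected covers agree with those of $A$. It is negligible by Theorem \ref{thm McG} and Lemma \ref{lem Zab} (3).

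It follows that $2$ induces a self-equivalence of $\Map(H,\hS^n)$. So $\Map(H,\hS^n)\simeq\Map(H',\hS^n)$, where $H'$ is the mapping telescope of $2:H\to H$. The space $H'$ is simply connected and its homotopy groups are odd torsion, so it has the mod $2$ homology of a point. Thus $H$ is negligible. By repeated use of Lemma \ref{lem Zab} (2), so is $\Omega^2(T\langle k+2\rangle)\simeq(\Omega^2\Psi)\langle k\rangle$. Now apply Lemma \ref{lem Zab} (3).
\end{proof}

\begin{lem} \label{lem large}
Let $E$ be a connected $\ZZ_2$-space whose homotopy groups are $2$-primary torsion and whose $v_1$-periodic homotopy groups vanish. Then $\find(E)=\infty$.
\end{lem}
\begin{proof}
We may assume that $E$ is a free $\ZZ_2$-complex. Put $\pi=\pi_1(\overline E)$. The homotopy fiber of $\overline E\to B\pi$ is the universal cover of $E$, which is $K_*$-acyclic by Theorem \ref{thm Bous}. Hence $\overline E\to B\pi$ induces an isomorphism on $K_*(-;\QQ/\ZZ)$. The class $\sigma$ comes from $B\pi$, through the surjection $\pi\to\ZZ_2$ with kernel $\pi_1(E)$. Since $\pi$ is a $2$-primary torsion group, it contains a finite cyclic $2$-group $C$ which maps onto $\ZZ_2$.

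By Atiyah \cite{Atiyah}, the inverse limit of the groups $K^0$ of the finite skeleta of $BC$ is the completed representation ring of $C$. In this ring $1-\sigma$ has infinite additive order. So for any $s$ there is a finite skeleton $B_0$ on which $2^{s-1}(1-\sigma)\ne0$. The Kronecker pairing identifies $K_0(B_0;\QQ/\ZZ)$ with ${\rm Hom}(K^0(B_0),\QQ/\ZZ)$, so some class $\beta\in K_0(B_0;\QQ/\ZZ)$ pairs non-trivially with $2^{s-1}(1-\sigma)$.

Push $\beta$ forward to $B\pi$ and lift it to $\overline E$. The lift is supported on a finite subcomplex $\overline X$, where $X\subset E$ is invariant. Then $2^{s-1}(1-\sigma)\neq0$ in $K^0(\overline X)$, and \eqref{eq K} gives $\ind(X)\ge2s$.
\end{proof}

Let $\ZZ_2$ act on the disk $D^2$ and its boundary $S^1$ by $t\mapsto-t$.

\begin{dfn}
A finite free $\ZZ_2$-complex $Y_0$ is {\it $d$-admissible} if there is a $\ZZ_2$-map $f:Y_0\times S^1\to S^d$ whose composite with $S^d\to T_0$ extends to a $\ZZ_2$-map $g:Y_0\times D^2\to T_0$.
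\end{dfn}

We can now give the main construction.

\begin{prop} \label{prop construction}
Let $n\ge2$, and suppose that some $d$-admissible complex $Y_0$ has no $\ZZ_2$-map to $\hS^n$. Then there is a finite free $\ZZ_2$-complex $Y$ with $\ind(Y)>n$ and the following property. For every $N$ there is a finite free $\ZZ_2$-complex $X$ with $\ind(X)\ge N$ and $\ind(X\times Y)\le d$.
\end{prop}
\begin{proof}
Let $E$ be the space of pairs $(y,\delta)$, where $y\in Y_0$ and $\delta:D^2\to T$ is a lift of $g(y,-)$ whose restriction to $S^1$ is the image of $f(y,-)$. Its involution sends $(y,\delta)$ to the pair of $\tau y$ and $t\mapsto\tau\delta(-t)$. The projection $E\to Y_0$ is a $\ZZ_2$-map and a fibration with fibers weakly equivalent to $\Omega^2\Psi$. By Lemmas \ref{lem descent} and \ref{lem negligible}, we have $\find(E)>n$. Choose a finite free $\ZZ_2$-complex $Y$ of index greater than $n$ with a $\ZZ_2$-map to $E$. This map gives a $\ZZ_2$-map $H:Y\times D^2\to T$, together with an equivariant lift $\widetilde f:Y\times S^1\to\widetilde S$ of its restriction to $Y\times S^1$.

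Next put
$$\XX=\{(t,s)\in D^2\times\Map(Y,\widetilde S)\;|\;s\text{ is a lift of }H(-,t)\},$$
with the involution $(t,s)\mapsto(-t,\tau s\tau)$. Evaluation is a $\ZZ_2$-map $\XX\times Y\to\widetilde S\simeq_{\ZZ_2}S^d$. So it suffices to show that $\find(\XX)=\infty$.

The map $t\mapsto(t,\widetilde f(-,t))$ is a $\ZZ_2$-map $S^1\to\XX$. Hence the path component $\XX_0$ containing its image is invariant. Since $\XX\to D^2$ is a fibration, $\XX$ is weakly equivalent to the space of sections of a fibration over $Y$ with fiber $\Phi$. We build $Y$ one cell at a time. When an $m$-cell is added, the restriction map of section spaces is a fibration whose non-empty fibers are weakly equivalent to $\Omega^m\Phi$. By induction, at every base point of $\XX$ the homotopy groups in positive degrees are $2$-primary torsion and the $v_1$-periodic homotopy groups vanish. Lemma \ref{lem large} now gives $\find(\XX_0)=\infty$.
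\end{proof}

\section{Admissible complexes}

The purpose of this section is to supply the complexes $Y_0$ needed in Proposition \ref{prop construction}. We regard $S^3$ as the group of unit quaternions, and $S^2$ as the set of imaginary unit quaternions.

\subsection{The case $d=3$}
Put $R=(\CP^1)^m$. Let $x_1,\dots,x_m\in H^2(R;\ZZ)$ be the standard generators, and let $L$ be the line bundle with first Chern class $x=x_1+\dots+x_m$. Let $\ZZ_2$ exchange the factors of $R\times R$, and let $\Lambda$ be the line bundle $L\boxtimes L$ with the involution $v\otimes v'\mapsto-v'\otimes v$. This involution is $-1$ on the fibers over the diagonal. Hence the unit circle bundle $Y_m$ of $\Lambda$ is a closed manifold with a free involution.

\begin{lem} \label{lem adm3}
The complex $Y_m$ is $3$-admissible.
\end{lem}
\begin{proof}
Multiply $m$ copies of a generator $S^2\to\Omega S^3$. We get a map $R\to\Omega S^3$ which pulls back a generator of $H^2$ to $x$. Following each loop by a fixed path from $1$ to $-1$, we obtain $\lambda:R\times[0,1]\to S^3$ with $\lambda(r,0)=1$ and $\lambda(r,1)=-1$. Define a $\ZZ_2$-map $f:R\times R\times S^1\to S^3$ by
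$$f(r,r',e^{\pi it})=\lambda(r,t),\qquad f(r,r',-e^{\pi it})=-\lambda(r',t)\qquad(0\le t\le1).$$

The space $T_0$ is a $K(\ZZ,3)$, and $\tau$ acts trivially on $\pi_3$. Let $A$ be a free $\ZZ_2$-complex with a $\ZZ_2$-map to $R\times R$. The only obstruction to extending the induced map $A\times S^1\to T_0$ equivariantly over $A\times D^2$ lies in
$$H^4\big(\overline{A\times D^2},\overline{A\times S^1};\ZZ\big)\cong H^2(\overline A;\ZZ).$$
By naturality it is pulled back from the obstruction $o\in H^2((R\times R)_h;\ZZ)$ for $A=R\times R\times S^\infty$.

Since $R\times R$ is simply connected and has a fixed point, a class in $H^2((R\times R)_h;\ZZ)$ is determined by two restrictions: the one to $R\times R$, and the one to the copy of $\RP^\infty$ given by a fixed point. The first restriction of $o$ is the slant product of $f^*[S^3]$ with $[S^1]$. As the antipodal map of $S^3$ has degree $1$, this is $\pm(x\otimes1+1\otimes x)$. The second restriction is the non-zero element of $H^2(\RP^\infty;\ZZ)$. Indeed, otherwise there would be a $\ZZ_2$-map $S^\infty\to T_0$. Its restriction to $S^4$ would lift to $S^3$, since $S^3\to T_0$ is $4$-connected, and this contradicts the Borsuk--Ulam theorem.

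Therefore $o=\pm c_1(\Lambda)$, and this class vanishes on $\overline{Y_m}$.
\end{proof}

\begin{lem} \label{lem index3}
If $s\ge2$ and $m=2^s-1$, then there is no $\ZZ_2$-map $Y_m\to\hS^{2s-1}$.
\end{lem}
\begin{proof}
Suppose that there is one. The map $\RP^{2s-1}\to(\hS^{2s-1})_h$ is a mod $2$ homology equivalence, so it induces an isomorphism on $K^*(-;\ZZ/2^r)$ for every $r$. By \eqref{eq K}, the element $2^{s-1}(1-\sigma)$ of $K^0(\overline{Y_m})$ is then divisible by every power of $2$. It is also a $2$-primary torsion element of a finitely generated group, so it is zero.

Since $K^0(\overline{Y_m})=K^0_{\ZZ_2}(Y_m)$, the Gysin sequence gives $\xi\in K^0_{\ZZ_2}(R\times R)$ with
$$2^{s-1}(1-\sigma)=(1-\Lambda)\xi.$$
For $\theta\in K^0_{\ZZ_2}(R\times R)$, let $\theta_-\in K^0(R)$ be obtained by restricting $\theta$ to the diagonal and putting $\sigma=-1$. Then $\Lambda_-=-L^2$, and hence $\ch(\xi_-)=2^s/(1+e^{2x})$.

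We apply the Lefschetz formula of Atiyah and Segal \cite{AS} to the holomorphic involution of $R\times R$. Its fixed set is the diagonal, with normal bundle $TR$. The trace of $\tau$ on the equivariant Euler characteristic of $\theta$ is thus
$$\int_R\ch(\theta_-)\prod_{i=1}^m\frac{1+x_i}{1+e^{-2x_i}}=2^{-m}\int_R\ch(\theta_-)\,e^{2x},$$
where we used $x_i^2=0$. This trace is an integer. Take $\theta=-\xi\Lambda^{-1}$, and note that $\int_Rx^m=m!$ and
$$\frac1{1+e^t}=\sum_{j\ge1}(1-2^j)B_j\frac{t^{j-1}}{j!},$$
where the $B_j$ are the Bernoulli numbers. We find that
$$2^{-m}\int_R\frac{2^s}{1+e^{2x}}=2^s\,\frac{(1-2^{m+1})B_{m+1}}{m+1}=(1-2^{m+1})B_{m+1}$$
is an integer. But $B_{m+1}$ has an even denominator by the von Staudt--Clausen theorem. This is a contradiction.
\end{proof}

\subsection{The case $d=2$}
Let $S_j$ be the join $S^2*S^j$, where $\ZZ_2$ acts trivially on $S^2$ and antipodally on $S^j$. Its orbit space is $\Sigma^3\RP^j$. Let $D$ be the $5$-disk bounded by $S_1$, with the linear action. Let $q:S_1\to S^3$ be the invariant map induced by the suspended Hopf map $\eta:\Sigma^3\RP^1=S^4\to S^3$.

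The space $S_{j+2}=S_1*S^j$ is obtained from $D\times S^j$ by projecting $S_1\times S^j$ onto $S_1$. Hence the map $(v,z)\mapsto q(v)$ on $S_1\times S^j$ has an invariant extension to $D\times S^j$ if and only if $\eta$ extends over $\Sigma^3\RP^{j+2}$. The same holds with $S^3$ replaced by its completion.

\begin{lem} \label{lem eta}
The map $\eta$ extends over $\Sigma^3\RP^3$. Its composite with the completion map of $S^3$ does not extend over $\Sigma^3\RP^4$.
\end{lem}
\begin{proof}
Since $2\eta=0$, it extends over $\Sigma^3\RP^2$. The top cell of the parallelizable manifold $\RP^3$ splits off stably, and $\pi_5(\Sigma^3\RP^2)$ is in the stable range. So $\Sigma^3\RP^3\simeq\Sigma^3\RP^2\vee S^6$, which proves the first assertion.

Suppose that an extension over $\Sigma^3\RP^4$ exists. The reduced mod $2$ cohomology of its mapping cone has a basis consisting of a class $u$ of degree $3$ and the classes $\Sigma^4w^i$ $(1\le i\le4)$, where $w$ generates $H^1(\RP^4)$. We have $\Sq^2u=\Sigma^4w$, so
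$$\Sq^2\Sq^3u=\Sq^2\Sq^1\Sigma^4w=\Sigma^4w^4\neq0.$$
On the other hand $\Sq^2\Sq^3=\Sq^5+\Sq^4\Sq^1$, and both $\Sq^5u$ and $\Sq^1u$ vanish for degree reasons.
\end{proof}

Define a free $\ZZ_2$-complex by
$$Y_*=S^2\cup_\alpha(D\times S^2),\qquad\alpha:S_1\times S^2\to S^2,\quad\alpha(v,z)=q(v)\,z\,q(v)^{-1},$$
where both copies of $S^2$ have the antipodal action. The cells of the pair $(Y_*,S^2)$ have dimension at least $5$.

\begin{lem} \label{lem adm2}
The complex $Y_*$ is $2$-admissible and has no $\ZZ_2$-map to $\hS^2$.
\end{lem}
\begin{proof}
By Lemma \ref{lem eta}, there is an invariant map $\widetilde q:D\times S^1\to S^3$ with $\widetilde q(v,t)=q(v)$ for $v\in S_1$. Define $f:Y_*\times S^1\to S^2$ to be the projection on $S^2\times S^1$, and put $f((v,z),t)=\widetilde q(v,t)\,z\,\widetilde q(v,t)^{-1}$. This $\ZZ_2$-map extends over $S^2\times D^2$ by the projection. The remaining cells of $Y_*\times D^2$ have dimension at least $7$, so the composite to $T_0$ extends over them. Thus $Y_*$ is $2$-admissible.

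Suppose that $\varphi:Y_*\to\hS^2$ is a $\ZZ_2$-map. In the mod $2$ Serre spectral sequences of $(S^2)_h$ and $(\hS^2)_h$ over $\RP^\infty$, the generator of $H^2$ of the fiber transgresses to $w^3\neq0$. So $\varphi|_{S^2}$ is a mod $2$ homology equivalence, and it induces a weak equivalence $\Map(\hS^2,\hS^2)\to\Map(S^2,\hS^2)$. Passing to homotopy fixed points, we see that after composing $\varphi$ with an equivariant self-map of (a free model of) $\hS^2$, we may assume that $\varphi|_{S^2}$ is the completion map. Then $\alpha$, regarded as a map to $\hS^2$, extends equivariantly over $D\times S^2$.

Let $C=S^2\times_{S^3}ES^3$ be the Borel construction for the conjugation action of $S^3$. It is a $K(\ZZ,2)$, and it inherits the antipodal involution. The two maps $(z,p)\mapsto z$ and $(z,p)\mapsto pzp^{-1}$ exhibit $S^2\times S^3$, with the trivial involution on $S^3$, as the equivariant homotopy pullback of $S^2\to C\leftarrow S^2$. All these spaces are simply connected, so the square remains a homotopy pullback after completion \cite{BK}.

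Consider the $\ZZ_2$-map $(v,z)\mapsto(z,q(v))$ from $S_1\times S^2$ to the completion of $S^2\times S^3$. Its two composites to $\hS^2$ are the projection and $\alpha$, and both extend equivariantly over $D\times S^2$. The given homotopy between their images in $\widehat C$ also extends equivariantly, because $\widehat C$ has only a second homotopy group and the relative cells have dimension at least $6$. Hence the map itself extends equivariantly over $D\times S^2$. Projecting to the completion of $S^3$, we contradict Lemma \ref{lem eta}.
\end{proof}

\section{Products which map to $S^2$}

In this section we prove the following theorem.

\begin{thm} \label{thm two}
If $X$ and $Y$ are finite free $\ZZ_2$-complexes and $\ind(X\times Y)\le2$, then $\min\{\ind(X),\ind(Y)\}\le3$.
\end{thm}

Let $S^1\subset S^3$ be the group of unit complex numbers, acting by left multiplication. The Hopf map $h:S^3\to S^2$, $h(p)=p^{-1}ip$, is the quotient by this action, and $h(jp)=-h(p)$. We parametrize loops by $O=\RR/2\ZZ$, with the involution $t\mapsto t+1$. Put
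$$\LL=\Map(O,S^3)/S^1,\qquad(\tau\gamma)(t)=j\gamma(t+1).$$
We first show that one of the factors maps to $\LL$, and then that $\find(\LL)\le3$. The use of fundamental groups in the first step follows Section 6 of \cite{Matsushita}.

\begin{prop} \label{prop to L}
Let $X$ and $Y$ be connected finite free $\ZZ_2$-complexes of index at least $2$, and let $F:X\times Y\to S^2$ be a $\ZZ_2$-map. Then $X$ or $Y$ has a $\ZZ_2$-map to $\LL$.
\end{prop}
\begin{proof}
Since $X$ has no $\ZZ_2$-map to $S^1$, the homomorphism $H_1(\overline X;\ZZ)\to\ZZ_2$ of the double cover does not lift to $\ZZ$ (Lemma 6.1 of \cite{Matsushita}). So it is non-zero on some torsion class. A loop representing this class is covered by a $\ZZ_2$-map $\ell:O\to X$. The class of $\ell$ is the transfer of a torsion class, so it is torsion. Choose $\ell':O\to Y$ in the same way. Then $F$ has degree zero on the product of $\ell$ with any loop in $Y$, and on the product of any loop in $X$ with $\ell'$.

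In particular, $F\circ(\ell\times\ell')$ lifts to a map $G:O\times O\to S^3$. Define $\phi:O\times O\to S^1$ by
$$G(s+1,t+1)=j\,\phi(s,t)\,G(s,t).$$
Applying this identity twice gives $\phi(s+1,t+1)=-\phi(s,t)$. So $\phi$ has odd degree on the diagonal, and hence even degree in one of the two variables. By symmetry we may assume that this variable is $s$. Multiplying $G$ on the left by $e^{\pi ins}$ changes the degree in $s$ by $-2n$, so we may assume that it is zero.

Let $\LL'$ be the quotient of $\Map(O,S^3)$ by the pointwise action of the group of degree zero loops in $S^1$. Then $\LL'\to\Map(O,S^2)$ is an infinite cyclic covering and a $\ZZ_2$-map. Consider the $\ZZ_2$-map $Y\to\Map(O,S^2)$ given by $y\mapsto F(\ell(-),y)$. The monodromy of the covering along a loop in $Y$ is the degree of $F$ on the corresponding torus, which is zero. So this map has a lift $\psi:Y\to\LL'$, and we may choose it so that $\psi(\ell'(t))=[G(-,t)]$.

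We have $G(s,t+1)=\phi(s+1,t)^{-1}\,j\,G(s+1,t)$, and $\phi(-,t)$ has degree zero. Therefore $\psi\tau$ and $\tau\psi$ agree on the image of $\ell'$. They are lifts of the same map and $Y$ is connected, so $\psi$ is equivariant. Finally, $\LL\to\LL'$ is a $\ZZ_2$-map and a bundle with contractible fibers, so $\psi$ lifts to a $\ZZ_2$-map $Y\to\LL$.
\end{proof}

\begin{prop} \label{prop L}
We have $\find(\LL)\le3$.
\end{prop}

To prove this, we construct an equivariant map $\LL\to S^3$ which is discontinuous along a pair of walls, and then improve the discontinuity repeatedly. We begin with some notation. Put
$$W=(S^3\times S^3)/S^1,\qquad\tau[p,p']=[jp',jp].$$
The map $\LL\to W$ given by $[\gamma]\mapsto[\gamma(0),\gamma(1)]$ is a $\ZZ_2$-map and a fiber bundle. Put $u[p,p']=h(p)$ and $u'=u\tau$, so that $u'[p,p']=-h(p')$. We use the same letters for the induced maps on $\LL$. The map $(u,u'):W\to S^2\times S^2$ is a circle bundle, and it is equivariant for the exchange of the factors.

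Choose a closed round disk $\Delta\subset S^2$ disjoint from $-\Delta$, and a section $e$ of $h$ over $\Delta$. The formula $(y,y',z)\mapsto[e(y),jz\,e(y')]$ identifies $\Delta\times\Delta\times S^1$ with the subspace $N_W=\{u,u'\in\Delta\}$ of $W$. In these coordinates
$$\tau(y,y',z)=(y',y,-z).$$
Let $N\subset\LL$ be the preimage of $N_W$. For $\zeta\in S^1$, the {\it wall} $\Sigma_\zeta$ is the subset $\{z=\zeta\}$ of $N$, and $\partial\Sigma_\zeta$ is its part over $\partial(\Delta\times\Delta)$. Note that $\tau\Sigma_\zeta=\Sigma_{-\zeta}$, and that $N$ is the product of $\Sigma_\zeta$ and an arc near $\Sigma_\zeta$.

To cut $\LL$ along $\Sigma_\zeta$ means to replace the wall by two copies, one for each side, glued along $\partial\Sigma_\zeta$. A continuous map $F$ from the cut space to a topological group has two boundary values $F_\pm$ on $\Sigma_\zeta$, where $F_+$ is taken on the side of increasing $\arg z$. We call $F_+F_-^{-1}$ the {\it jump} of $F$. It equals $1$ on $\partial\Sigma_\zeta$.

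For $r\ge1$, let $G_r$ be the realization of the simplicial group of those singular simplices of $S^3$ which send the $(r-1)$-skeleton to $1$. This is a topological group, and the natural homomorphism $\rho:G_r\to S^3$ is an $(r-1)$-connected cover. Consider the following statement.

\begin{quote}
$(J_r)$ For some $\zeta$, there is an equivariant map $F$ from $\LL$, cut along $\Sigma_\zeta$ and $\Sigma_{-\zeta}$, to the antipodal $S^3$, whose jump along $\Sigma_\zeta$ is homotopic rel $\partial\Sigma_\zeta$ to $\rho\kappa$ for some map $\kappa:(\Sigma_\zeta,\partial\Sigma_\zeta)\to(G_r,1)$.
\end{quote}

When $(J_r)$ holds, we may use a collar to assume that $\kappa=1$ near $\partial\Sigma_\zeta$. By modifying $F$ on one side of $\Sigma_\zeta$, and equivariantly near $\Sigma_{-\zeta}$, we may also assume that the jump equals $\rho\kappa$. We always do so.

\begin{lem} \label{lem J1}
The statement $(J_1)$ holds.
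\end{lem}
\begin{proof}
Let $W_1$ be the closure of $W\setminus N_W$. Take a smooth homotopy from the identity of $S^2$ to a map which collapses the complement of $\Delta$ to a point. Apply it to both factors of $S^2\times S^2$, and lift it to $W$ by an invariant connection. This gives a $\ZZ_2$-map from $W_1$ to the preimage $W_2\subset W$ of $S^2\vee S^2$, which is a $3$-dimensional free $\ZZ_2$-complex.

The space $W$ lies in $\CP^3=S^7/S^1$, and the same formula defines an involution there. The invariant line $\{[p,p]\}$ is an antipodal $2$-sphere. Since $(\CP^3,\CP^1)$ is $3$-connected, $W_2$ has a $\ZZ_2$-map to this line. So we have a $\ZZ_2$-map $W_1\to S^2\subset S^3$.

Extend this map over $\Delta\times\Delta\times\{{\rm Im}\,z\ge0\}$ with values in a hemisphere of $S^3$, and over the other half of $N_W$ by equivariance. Pulling back to $\LL$, we get a map $F$ as in $(J_1)$ with $\zeta=1$. The condition on the jump is automatic, since $G_1\to S^3$ is a based homotopy equivalence.
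\end{proof}

\begin{lem} \label{lem J2}
The statement $(J_r)$ implies $(J_{2r})$.
\end{lem}
\begin{proof}
Let $\zeta$, $F$, and $\kappa$ be as in $(J_r)$. We first find a $G_r$-valued map $g$ on $\LL$, cut along $\Sigma_\zeta$, which has jump $\kappa$ and equals $1$ wherever $u\notin{\rm int}\,\Delta$.

Put $U=\{u\in\Delta\}\subset\LL$ and $\partial U=\{u\in\partial\Delta\}$, so that $(U,\partial U)\cong(\Delta,\partial\Delta)\times\Omega S^3$. Cut the trivial $G_r$-bundle over $U$ along $\Sigma_\zeta$, and reglue it by left multiplication with $\kappa$. We get a numerable bundle whose sections are the maps with jump $\kappa$. The constant $1$ is a section over $\partial U$ and over $U\setminus N$.

For $0\le s\le1$, define $\nu_s:O\to O$ by $\nu_s(t)=\min\{(1+s)t,2\}$ for $0\le t\le2$. The maps $[\gamma]\mapsto[\gamma\nu_s]$ form a homotopy of $U$ which starts at the identity and preserves $u$. Since $\nu_1(1)=\nu_1(0)$, the final map takes values in $\{u'=-u\}$, which is disjoint from $N$. So the section $1$ lifts this homotopy over $U\times\{1\}\cup\partial U\times[0,1]$. Extend the lift over $U\times[0,1]$. At $s=0$ it is a section over $U$ which equals $1$ on $\partial U$. Extending it by $1$, we obtain $g$.

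Put $g'=g\tau$. This map jumps only along $\Sigma_{-\zeta}$, and it equals $1$ wherever $u'\notin{\rm int}\,\Delta$. Define
$$F'=\begin{cases}\rho(g'^{-1}g^{-1})\,F&\text{on the half }\{{\rm Re}(z/\zeta)\ge0\}\text{ of }N,\\ \rho(g^{-1}g'^{-1})\,F&\text{elsewhere.}\end{cases}$$
Outside the interior of $N$, one of $g$ and $g'$ equals $1$, so the two formulas agree there. The involution exchanges $g$ with $g'$ and exchanges the two halves of $N$, so $F'$ is equivariant. The map $\rho(g)^{-1}F$ has no jump along $\Sigma_\zeta$. Hence $F'$ has no jump along $\Sigma_\zeta$, and by equivariance none along $\Sigma_{-\zeta}$.

Thus $F'$ jumps only along $\Sigma_{\pm i\zeta}$, and its jump along $\Sigma_{i\zeta}$ is the commutator $\rho(g^{-1}g'^{-1}gg')$. This factors through based maps
$$\Sigma_{i\zeta}/\partial\Sigma_{i\zeta}\xrightarrow{\;g\wedge g'\;}G_r\wedge G_r\longrightarrow S^3.$$
Since $G_r\wedge G_r$ is a $(2r-1)$-connected CW complex, the second map lifts to $G_{2r}$ up to based homotopy. This proves $(J_{2r})$.
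\end{proof}

\begin{proof}[Proof of Proposition \ref{prop L}]
Let $Y\to\LL$ be a $\ZZ_2$-map from a finite free $\ZZ_2$-complex. By Lemmas \ref{lem J1} and \ref{lem J2}, the statement $(J_r)$ holds for some $r>\dim Y$. The wall $\Sigma_\zeta$ embeds in $\overline\LL$. Cut the trivial $G_r$-bundle over $\overline\LL$ along it, and reglue by $\kappa$. The formula $g\mapsto\rho(g)^{-1}F$ defines a map over $\overline\LL$ from this bundle to the bundle $(\LL\times S^3)/\ZZ_2$. Since $G_r$ is $(r-1)$-connected, the pullback of the first bundle to $\overline Y$ has a section. Hence so does the pullback of the second, and such a section is a $\ZZ_2$-map $Y\to S^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm two}]
We may assume that both indices are at least $2$. A pair of components exchanged by $\tau$ has index $0$. So we may replace $X$ and $Y$ by invariant components of the same indices. Now apply Propositions \ref{prop to L} and \ref{prop L}.
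\end{proof}

\section{Proof of Theorem \ref{main}}

We now assemble the results of the previous sections.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ and $Y$ realize $(a,b,c)$. Then $c\le\min\{a,b\}$. If $a,b\ge1$, then $X$ and $Y$ have invariant components, and so does $X\times Y$. Thus $c=0$ implies $\min\{a,b\}=0$. Corollary 1.4 of \cite{Matsushita} states that if $X\times Y$ has a $\ZZ_2$-map to $S^1$, then so does one of the factors. Thus $c=1$ implies $\min\{a,b\}=1$. If $c=2$, then $\min\{a,b\}\le3$ by Theorem \ref{thm two}. So one of (1), (2), and (3) holds.

Conversely, the triples in (1) are realized by $S^a$ and $S^b$, since $S^a\times S^b$ contains an antipodal sphere of dimension $\min\{a,b\}$. For the other triples we may assume that $a\ge b$. There are finite free $\ZZ_2$-complexes $X$ and $Y$ with
$$\ind(X)\ge a,\qquad\ind(Y)\ge b,\qquad\ind(X\times Y)\le c.$$
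In case (2), this follows from Proposition \ref{prop construction} with $d=3$ and Lemmas \ref{lem adm3} and \ref{lem index3}, taking $2s\ge b$. In case (3), it follows from Proposition \ref{prop construction} with $d=n=2$ and Lemma \ref{lem adm2}.

The inclusion $S^n\to S^{n+1}$ is null-homotopic, so the index grows by at most one from each skeleton to the next. Passing to skeleta, we may therefore assume that $\ind(X)=a$ and $\ind(Y)=b$. Finally, replace $X$ and $Y$ by $X\sqcup S^c$ and $Y\sqcup S^c$. Their indices do not change. Each of the four pieces of their product has a $\ZZ_2$-map to $S^c$, and one piece contains a diagonal $S^c$. So the product has index $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor join}]
We argue as in \cite{D}. Take $X$ and $Y$ of index $n$ with $\ind(X\times Y)\le3$. The join is covered by two invariant open sets which retract equivariantly onto $X\sqcup Y$ and $X\times Y$. A partition of unity then gives a $\ZZ_2$-map $X*Y\to S^n*S^3=S^{n+4}$.
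\end{proof}

\begin{proof}[Proof of Corollary \ref{cor graph}]
Take finite free $\ZZ_2$-simplicial complexes $X$ and $Y$ of index $n$ with a $\ZZ_2$-map $|X|\times|Y|\to S^3\to|B(J)|$. Let $A$ be Csorba's functor, which is left adjoint to $B$ by Theorem 1.5 of \cite{Matsushita}. Put $G=A(\Sd^lX)$ and $H=A(\Sd^lY)$. These graphs have no loops, since the actions are free. By Corollary 4.3 of \cite{Matsushita}, the map $|X|\times|Y|\to|B(J)|$ yields a homomorphism $G\times H\to J$ for large $l$. The units $\Sd^lX\to B(G)$ and $\Sd^lY\to B(H)$ show that both box complexes have index at least $n$. If $n>\ind(|B(J)|)$, then neither $G$ nor $H$ has a homomorphism to $J$.
\end{proof}

\begin{rem}
Let $\Gamma$ be a non-trivial cyclic $2$-group or a generalized quaternion group, and let $\ZZ_2$ be its unique subgroup of order $2$. For a free $\ZZ_2$-complex $X$, the coinduced space $\Map_{\ZZ_2}(\Gamma,X)\cong X^{|\Gamma|/2}$ is a free $\Gamma$-space on which $\ZZ_2$ acts diagonally. So its $\Gamma$-index is at least $\ind(X)$. Since coinduction preserves products, Theorem \ref{main} gives pairs of $\Gamma$-complexes of arbitrarily large index whose product has index at most $3|\Gamma|/2$. This answers Questions 1 and 2 of \cite{D} for these groups as well. We have not treated cyclic groups of odd prime power order.
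\end{rem}

\end{document}
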